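\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{How large can the curvature of an ancient Ricci flow be?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete three-dimensional ancient Ricci flow has bounded
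curvature. No noncollapsing is assumed. This answers a question of Hamilton.
By comparing the length of a short geodesic loop with the area needed to fill
it, we show that the loop stays short at all earlier times. It also follows
that a non-flat complete ancient solution on $\R^3$ either is the Bryant
soliton or converges backwards in time, without rescaling, to a flat
$\R^2\times\Sph^1$. The restriction on the dimension is sharp: we construct a
complete eternal Ricci flow on $\R^4$ with positive curvature operator whose
curvature is unbounded at every time.
\end{abstract}

\maketitle

\section{Introduction and main results}

A solution of the Ricci flow
\begin{equation}\label{RF}
\frac{\partial}{\partial t}g(t)=-2\Ric(g(t))
\end{equation}
on a connected manifold $M$ is called \emph{ancient} if it is defined for all
$t\le 0$, \emph{eternal} if it is defined for all $t\in\R$, and
\emph{complete} if each $g(t)$ is complete. Most of the theory of ancient
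solutions assumes in addition that the curvature is bounded. In dimension
three the lower bound is known to be automatic: B.-L.~Chen \cite{Chen} proved
that a complete ancient solution has nonnegative sectional curvature.
Hamilton asked whether the upper bound can fail, that is, whether there is a
nonnegatively curved three-dimensional ancient solution with unbounded
curvature.

The question is recorded by Cabezas-Rivas and Wilking \cite[Section 8]{CW}.
Partly guided by Hamilton's picture of a possible counterexample, they
constructed a complete nonnegatively curved solution on
$\R^3\times[0,\infty)$ with unbounded curvature at each time. It contains a
divergent sequence of regions which resemble the product of a line with
thinner and thinner cigar solitons. Thus no length of the past, as long as it
is finite, forces a curvature bound.

For $\kappa$-noncollapsed solutions the cigar cannot appear, and one bounds
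the curvature by excluding arbitrarily small necks. This argument goes back
to Perelman \cite[11.7]{P1}; see Cho and Li \cite{CL} for higher dimensional
versions. Three-dimensional $\kappa$-solutions have since been classified by
Brendle \cite{Br} and by Brendle, Daskalopoulos and \v Se\v sum \cite{BDS}.
However, Lai's flying wings \cite{Lai1} show that a positively curved ancient
solution on $\R^3$ can be collapsed, with cigars at infinity. So the
difficulty in Hamilton's question is to compare the sizes of cigars which lie
far apart. Our first result settles the question.

\begin{mainthm}\label{thm:bounded}
Let $(M^3,g(t))_{t\in(-\infty,0]}$ be a smooth complete ancient solution of
\eqref{RF}. Then
\[
\sup_{M\times(-\infty,0]}|\Rm|<\infty .
\]
\end{mainthm}

\noindent Hence the hypothesis of bounded curvature on time intervals
$(-\infty,t]$ can be dropped from any statement about complete
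three-dimensional ancient solutions. For instance, all of them satisfy
Hamilton's Harnack inequality \cite{H93}.

The proof also describes how an ancient solution can collapse. The following
dichotomy is a Ricci flow counterpart of X.-J.~Wang's theorem \cite{Wang}
that a convex ancient mean curvature flow either sweeps out all of space or
lies in a slab. For steady gradient solitons the corresponding asymptotic
geometry was determined by Lai \cite{Lai1,Lai2}.

\begin{mainthm}\label{thm:dichotomy}
Let $(M,g(t))$ be a non-flat complete ancient Ricci flow with $M$
diffeomorphic to $\R^3$. Then exactly one of the following holds.
\begin{enumerate}
\item[(a)] Up to scaling, $(M,g(t))$ is the Bryant soliton.
\item[(b)] There are $x\in M$ and $\ell_\infty\in(0,\infty)$ such that, as
$t\to-\infty$, the unrescaled manifolds $(M,g(t),x)$ converge in the smooth
Cheeger-Gromov sense to the flat manifold $\R^2\times\R/\ell_\infty\Z$. The
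number $\ell_\infty$ is the same for all such points $x$.
\end{enumerate}
\end{mainthm}

One might expect Theorem \ref{thm:bounded} to hold in all dimensions once
positivity of the curvature is imposed. This is false already in dimension
four.

\begin{mainthm}\label{thm:example}
There is a complete eternal Ricci flow $(\R^4,g(t))_{t\in\R}$ with positive
curvature operator such that $\sup_{\R^4}\scal_{g(t)}=\infty$ for every
$t\in\R$.
\end{mainthm}

\noindent Taking products with Euclidean spaces, we conclude that complete
$n$-dimensional ancient solutions with nonnegative curvature operator must
have bounded curvature if and only if $n\le3$. The example is collapsed. Its
shape is suggested by the ancient mean curvature flows out of polytopes of
Bourni, Langford and Tinaglia \cite{BLT}. Like the compact ancient Ricci flows
of Bourni, Buttsworth, Lafuente and Langford \cite{BBLL}, it is a limit of
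very old solutions on spheres with a short circle direction.

\section{Plan of the paper and strategy of proof}

Section \ref{sec:back} collects facts about Busemann functions and introduces
two scales at a point $x$ of a three-dimensional ancient solution: the
curvature radius $\rho(x)$ and twice the injectivity radius, $\ell(x)$. We
call $x$ thin if $\ell(x)\ll\rho(x)$.

Section \ref{sec:thin} deals with a single time slice. We show that the thin
part is fibred by short circles, and that the circle through $x$ bounds a disc
of area
\begin{equation}\label{eq:sketch}
A\le C\,\ell(x)^{1/3}\rho(x)^{5/3}
\end{equation}
(Proposition \ref{prop:fill}). What matters is that the exponent of $\rho$ is
less than $2$.

In Section \ref{sec:back-in-time} we follow a thin point into the past. By
Hamilton's minimal disc argument \cite{H99}, the filling area is at least of
order $|t|$ at time $t$. As long as $\ell$ is bounded, \eqref{eq:sketch} then
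gives $\rho\ge c|t|^{3/5}$. So the curvature near $x$ is integrable in time,
which in turn keeps $\ell$ bounded. For steady solitons, Lai
\cite{Lai1,Lai2} likewise played the length of the short circles against the
growth of the distance to the cigar tips; here the filling area replaces the
soliton structure. It follows that all thin points come out of the same flat
$\R^2\times\Sph^1$, and thus have comparable values of $\ell$. Unbounded
curvature would produce thin points with $\ell\to0$. This proves Theorems
\ref{thm:bounded} and \ref{thm:dichotomy}.

Theorem \ref{thm:example} is proved in Section \ref{sec:example}. The solution
looks like the product of a convex set in $\R^3$ with a unit circle, which is
closed up over the boundary. Each face moves inwards with speed $2$, so an edge
of dihedral angle $\alpha$ moves with speed about $4/\alpha$, and this requires
large curvature if $\alpha$ is small. Unlike a convex polygon, a convex
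polyhedron can have infinitely many angles tending to zero. To locate the faces
over arbitrarily long times we again use the filling area, for which there is
now an exact identity (Lemma \ref{lem:support}).

The main results quoted from the literature are stated in two appendices.

\section{Background material}\label{sec:back}

We write $K$ for the sectional curvature, and $B_t$, $d_t$ for balls and
distances with respect to $g(t)$. If $K\ge0$, then $0\le\Ric\le\frac12\scal$;
in particular $g(t)$ is nonincreasing in $t$. The letters $C$ and $c$ denote
positive universal constants which may change from line to line.

\subsection{Busemann functions}

Let $M$ be complete and noncompact with $K\ge0$, and let $o\in M$. Put
\[
b=\sup_\gamma\,\lim_{s\to\infty}\bigl(s-d(\gamma(s),\cdot)\bigr),
\]
where $\gamma$ runs over the rays from $o$. Any function which differs from
such a $b$ by a constant will be called a Busemann function. It is convex, and
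the sublevel sets $C_\alpha=\{b\le\alpha\}$ are compact. For $\alpha>\min b$
they are topological manifolds with boundary $b^{-1}(\alpha)$, see \cite{CG}.
Moreover, $b$ is \emph{steep}, by which we mean that it is $1$-Lipschitz and
that from every point there is a ray along which it increases with unit speed.
Steepness passes to pointed Gromov-Hausdorff limits.

For $\alpha\ge\min b$, the gradient flow of $-b$, stopped on reaching
$C_\alpha$, gives a deformation retraction of $M$ onto $C_\alpha$ through
$1$-Lipschitz maps (Sharafutdinov \cite{Sha}). It runs backwards along the rays
just mentioned, so it maps $b^{-1}(\beta)$ onto $b^{-1}(\alpha)$ for
$\beta\ge\alpha$. Hence the diameter of $b^{-1}(\alpha)$ is nondecreasing in
$\alpha$.

\begin{lem}\label{lem:slab}
If $M$ is diffeomorphic to $\R^3$, then each nonempty set
$b^{-1}([\alpha,\beta])$ is connected and simply connected.
\end{lem}

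\begin{proof}
The nonempty sublevel sets are deformation retracts of $M$, hence
contractible. This settles the case $\alpha\le\min b$. Otherwise the set
deformation retracts onto $b^{-1}(\alpha)$, which bounds a compact contractible
$3$-manifold and is therefore a $2$-sphere.
\end{proof}

\begin{lem}\label{lem:cone}
Let $(M_k,x_k)$ be complete manifolds with $K\ge0$, diffeomorphic to $\R^3$,
which converge in the pointed Gromov-Hausdorff sense to $(X,x)$. Suppose that
for some $L\ge0$ one of the following holds.
\begin{enumerate}
\item[(i)] There are Busemann functions $b_k$ with $b_k(x_k)=0$ such that the
diameter of $\{|b_k|\le L\}$ tends to infinity.
\item[(ii)] There are $r_k\to\infty$ and loops at $x_k$ of length at most $L$
which are not contractible in $B(x_k,r_k)$.
\end{enumerate}
Then the cone at infinity of $X$ has dimension at least $2$, and it contains
two rays from the apex which enclose an angle of at least $\pi/2$.
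\end{lem}

\begin{proof}
A loop as in (ii) lies in $\{|b_k|\le L\}$ and is contractible there by Lemma
\ref{lem:slab}. So (ii) implies (i). Assume (i). A subsequence of $b_k$
converges to a steep function $b$ on $X$. Since $\{|b_k|\le L\}$ is connected,
$\{|b|\le L\}$ contains points at every distance from $x$. Blowing down, we
obtain a steep function $b_\infty$ on the cone at infinity which vanishes at
the apex and has a zero at every distance from the apex.

Let $\gamma$ be a ray from the apex with $b_\infty(\gamma(s))=s$, and let $y$
be a zero at distance $1$. Then $d(y,\gamma(s))\ge s$ for all $s$, so the angle
between $y$ and $\gamma$ is at least $\pi/2$. In particular the cone is not a
half-line. Nor is it a line, because a steep function on a line has at most two
zeros: no ascending ray could start at the middle one of three.
\end{proof}

We also recall the \emph{splitting at infinity}, a consequence of Toponogov's
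theorem (see e.g.\ \cite[Chapter 5]{MT}). If $M$ is complete with $K\ge0$,
$d(o,p_k)\to\infty$ and $s_k/d(o,p_k)\to0$, then any smooth limit of
$(M,s_k^{-2}g,p_k)$ splits off a line.

\subsection{Time slices of ancient solutions}

\begin{defin}
A \emph{slice} is a non-flat Riemannian manifold $(M,g)$, diffeomorphic to
$\R^3$, such that $g=g(0)$ for some complete ancient Ricci flow $g(t)$. For
$x\in M$ we put
\[
\rho(x)=\sup\{r>0:\ \scal\le r^{-2}\text{ on }B(x,r)\},\qquad
\ell(x)=2\inj(x).
\]
For $\eps\in(0,1]$, the point $x$ is \emph{$\eps$-thin} if
$\ell(x)\le\eps\rho(x)$.
\end{defin}

The class of slices is invariant under scaling. By Theorem \ref{thm:chen},
slices have $K\ge0$, and if $g(0)$ is a slice, then so is each earlier $g(t)$.
We write $\rho(x,t)$ and $\ell(x,t)$ for the corresponding quantities; they are
continuous in $(x,t)$. The function $\rho$ is finite and $1$-Lipschitz in $x$.
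At an $\eps$-thin point, $\ell(x)$ is the length of a shortest geodesic loop
based at $x$, and
\begin{equation}\label{eq:vol}
\vol B(x,\ell(x))\ge c\,\ell(x)^3,\qquad
\vol B(x,\rho(x))\le C\,\ell(x)\rho(x)^2 .
\end{equation}
The first inequality follows from Rauch's theorem. The second is the
injectivity radius estimate of Cheeger, Gromov and Taylor
\cite[Theorem 4.3]{CGT}.

\begin{lem}\label{lem:reg}
Let $M$ be a slice.
\begin{enumerate}
\item[(a)] Let $\pi\colon U\to M$ be a local isometry, and let
$B(y,r)\subset U$ be a relatively compact ball of volume at least $vr^3$. Then
$\rho(\pi(y))\ge c(v)r$, and $|\nabla^j\Rm|\le C(j,v)r^{-2-j}$ on $B(y,r/8)$.
\item[(b)] A sequence of pointed slices $(M_k,x_k)$ with
$\inf_k\vol B(x_k,1)>0$ subconverges smoothly to a complete manifold.
\item[(c)] There is a universal $c_0>0$ such that $\rho(x,t)\ge c_0\rho(x,0)$
for $-c_0\rho(x,0)^2\le t\le0$.
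\end{enumerate}
\end{lem}

\begin{proof}
For (a), pull the flow back by $\pi$ and apply Theorem \ref{thm:perelman}(b)
and Shi's local derivative estimates. Applying (a) to balls of arbitrary radius
about $x_k$ gives (b). For (c), pull the flow back by the exponential map of
$g(0)$ to the ball of radius $\rho(x,0)$ in $T_xM$. At time $0$ the concentric
ball of half the radius is relatively compact and has volume at least
$c\rho(x,0)^3$. So Theorem \ref{thm:perelman}(b) applies.
\end{proof}

\section{The thin part of a time slice}\label{sec:thin}

\subsection{Loops contract at the scale of the curvature radius}

\begin{lem}\label{lem:contract}
There is a universal $C_1$ such that, in any slice, each loop of length $L$
based at $x$ is contractible in $B\bigl(x,C_1(L+\rho(x))\bigr)$.
\end{lem}

\begin{proof}
Otherwise we find, after scaling, pointed slices $(M_k,x_k)$ and loops at $x_k$
of length $L_k$ with $L_k+\rho(x_k)\to0$ which are not contractible in
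$U_k=B(x_k,k)$. Let $(\tilde U_k,\tilde x_k)$ be the universal cover of $U_k$,
and let $h_k$ be the deck transformation given by the loop. It has infinite
order by Theorem \ref{thm:papa}. Balls of radius less than $k$ about
$\tilde x_k$ are relatively compact. So, along a subsequence, $(M_k,x_k)$ and
$(\tilde U_k,\tilde x_k)$ converge to nonnegatively curved Alexandrov spaces
$X$ and $Y$ of dimension at most $3$. By Lemma \ref{lem:cone}, $\dim X\ge2$.

\smallskip
\emph{Claim.} $\dim Y=3$.
\smallskip

Since $\dim X\ge2$, there is $c_X>0$ with the following property. For each
small $\delta>0$ and all large $k$, the ball $B(x_k,1)$ contains a
$\delta$-separated set of at least $c_X\delta^{-2}$ points. Let
$\tilde y\in B(\tilde x_k,1)$ be a lift of one of them. By Bishop-Gromov,
$B(\tilde x_k,2)$ is covered by $m=m(\delta)$ sets of diameter less than
$\delta$. For large $k$ we have $mL_k<1$, so the points $h_k^j\tilde y$ with
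$0\le j\le m$ lie in $B(\tilde x_k,2)$. Hence some power $h_k^q$ with $q\ge1$
moves $\tilde y$ by less than $\delta$.

The sequence $(h_k^{qj}\tilde y)_{j\ge0}$ has steps shorter than $\delta$, and
it leaves $B(\tilde y,1)$ because $h_k$ has infinite order. It therefore
contains at least $1/(4\delta)$ points of $B(\tilde y,1)$ which are
$\delta$-separated. Lifts of different points of our set are
$\delta$-separated as well. Thus $B(\tilde x_k,2)$ contains a
$\delta$-separated set of at least $c_X\delta^{-3}/4$ points. Letting
$k\to\infty$ and then $\delta\to0$ proves the claim.

By continuity of the volume \cite{BGP}, $\vol B(\tilde x_k,1)$ is bounded away
from zero. By Lemma \ref{lem:reg}(a) so is $\rho(x_k)$, a contradiction.
\end{proof}

\subsection{A fibration by short circles}

Consider the flat manifolds
\[
N_1=\R^2\times\R/\Z,\qquad N_2=N_1/\iota,\qquad\text{where }
\iota(z,\theta)=(-z,\theta+\tfrac12).
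\]
Both are Seifert fibred by the images of the circles $\{z\}\times\R/\Z$, and
$N_2$ has one exceptional fibre, of multiplicity $2$.

\begin{lem}\label{lem:models}
Let $x_k$ be an $\eps_k$-thin point of a slice $M_k$, where $\eps_k\to0$ and
$\ell(x_k)=1$. Then $(M_k,x_k)$ subconverges smoothly to a manifold homothetic
to $N_1$ or to $N_2$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:reg}(b) there is a smooth limit $N$. It is complete,
noncompact, orientable and flat. Its injectivity radius is finite, so it
contains a noncontractible loop, and Lemma \ref{lem:cone}(ii) applies. If the
soul of $N$ were a surface, the cone at infinity would be one-dimensional.
Hence the soul is a circle, and $N$ is the quotient of $\R^3$ by a screw
motion. If the rotation has infinite order, the cone at infinity is a
half-line. If it has order $m$, angles at the apex are at most $\pi/m$.
Therefore $m\le2$.
\end{proof}

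\begin{lem}\label{lem:seifert}
There is a universal $\eps_0\in(0,1)$ such that the $\eps_0$-thin points of any
slice lie in an open set $\mathcal S$ which is Seifert fibred by smooth curves,
with multiplicities at most $2$. Let $f_x$ be the fibre through $x$, traversed
twice if it is exceptional. Then:
\begin{enumerate}
\item[(a)] If $x$ is $\eps_0$-thin, $f_x$ has length at most $3\ell(x)$. Along
a path $\sigma$ of $\eps_0$-thin points, the loops $f_{\sigma(s)}$ sweep out an
annulus of area at most $3\int_\sigma\ell\,ds$.
\item[(b)] In the situation of Lemma \ref{lem:models}, the fibrations converge
in $C^1$ to that of the limit, and the individual loops $f_x$ converge in
$C^2$.
\end{enumerate}
\end{lem}

\begin{proof}
We single out the fibres by a geometric condition. It is the one-dimensional
case of the quasi-parallel mean curvature condition of Lagac\'e and Lynch
\cite{LL}. Let $\gamma$ be a closed immersed curve of length $L$ whose normal
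holonomy is a rotation by an angle $\beta\in(-1,1)$, and let $J$ be the
rotation by $\pi/2$ in its normal bundle. The solutions of
$\nabla^\perp_s\xi=-\frac{\beta}{L}J\xi$ close up, and they form a
two-dimensional space $H_\gamma$ of normal fields. Call $\gamma$ a
\emph{helix} if its curvature vector belongs to $H_\gamma$. This notion does
not depend on the parametrization or on the scale of the metric. Helices solve
an ordinary differential equation, so they are smooth.

Let $g$ be a metric which is $C^3$-close to the flat one on a large compact
part of $N_1$. Consider the curves $\gamma(\theta)=(z+u(\theta),\theta)$, where
$u\in C^2(\R/\Z,\R^2)$ is small and has mean zero. Take the component of the
curvature vector which is $L^2$-orthogonal to $H_\gamma$, project it to $\R^2$,
subtract the mean, and call the result $\mathcal F(g,z,u)$. For the flat metric
and $u=0$, the space $H_\gamma$ consists of the constant fields. So for nearby
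data the last two operations are injective on $H_\gamma^\perp$, and
$\mathcal F=0$ if and only if $\gamma$ is a helix.

The map $\mathcal F$ is of class $C^1$. For the flat metric it vanishes at
$u=0$, where its derivative in $u$ is $u\mapsto u''$. This is an isomorphism
from $C^2$ functions of mean zero to $C^0$ functions of mean zero. By the
implicit function theorem, each $z$ determines a unique small solution $u_z$.
The map $(z,\theta)\mapsto(z+u_z(\theta),\theta)$ is $C^1$-close to the
identity, so the helices form a fibration. If $g$ is invariant under $\iota$,
uniqueness shows that $\iota$ takes the helix with parameter $z$ to the one
with parameter $-z$. The fibration then descends to $N_2$.

For $\eps_0$ small, Lemma \ref{lem:models} now gives a fibration of a
neighbourhood of $B(x,10\ell(x))$ for each $\eps_0$-thin point $x$. Let
$\mathcal S$ be the union, over all such $x$, of the fibres which meet
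$B(x,\ell(x))$. If two of these pieces overlap, then both lie in a region close
to one and the same model, and the fibres of both are $C^2$-close to fibres of
that model. By uniqueness they agree on the overlap. Statements (a) and (b)
follow from the construction, because a regular fibre in either model has
length at most $2\ell(x)$ for every $x$.
\end{proof}

\subsection{Filling the fibres}

For a loop $\gamma$, let $A(\gamma)$ be the infimum of the areas of Lipschitz
discs with boundary $\gamma$.

\begin{prop}\label{prop:fill}
Every $\eps_0$-thin point $x$ of a slice satisfies
\[
A(f_x)\le C\,\ell(x)^{1/3}\rho(x)^{5/3}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:contract}, $f_x$ is contractible in $B(x,4C_1\rho(x))$. By
Theorem \ref{thm:seifert} it is not contractible in $\mathcal S$, whose
components are noncompact. Hence this ball contains a point which is not
$\eps_0$-thin. Follow a minimal geodesic from $x$ towards it, and stop at the
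first point $z$ with
\begin{equation}\label{eq:z}
\ell(z)=\eps_0\rho(z).
\end{equation}
We obtain a path $\sigma$ of $\eps_0$-thin points of length at most
$4C_1\rho(x)$. For $y$ on $\sigma$ we have $\ell(y)\le\rho(y)\le C\rho(x)$. So
\eqref{eq:vol} and Bishop-Gromov give
\begin{equation}\label{eq:ell}
\ell(y)^3\le C\vol B(y,\ell(y))\le C\vol B(x,C\rho(x))
\le C\,\ell(x)\rho(x)^2 .
\end{equation}
By Lemma \ref{lem:seifert}(a), $f_x$ and $f_z$ bound an annulus of area at most
$C\ell(x)^{1/3}\rho(x)^{5/3}$.

In view of \eqref{eq:ell} and $\ell(x)\le\rho(x)$, it remains to show that
$A(f_z)\le C\ell(z)^2$ at points which satisfy \eqref{eq:z}. Suppose that
$z_k\in M_k$ are such points, with $\ell(z_k)=1$ and $A(f_{z_k})\to\infty$. By
Lemma \ref{lem:reg}(b) we may assume that $(M_k,z_k)$ converges smoothly, and
that the loops $f_{z_k}$, which have length at most $3$, converge uniformly to
a Lipschitz loop $f$. By Lemma \ref{lem:contract} they are contractible in
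balls of a fixed radius. Hence $f$ bounds a Lipschitz disc in the limit.
Transplanting this disc to $M_k$ and joining its boundary to $f_{z_k}$ by short
geodesics, we see that $A(f_{z_k})$ is bounded, a contradiction.
\end{proof}

\begin{cor}\label{cor:untwisted}
The model $N_2$ does not occur in Lemma \ref{lem:models}.
\end{cor}

\begin{proof}
Suppose it does. After moving the base points by a bounded distance and
rescaling, we may assume that $x_k$ lies on an exceptional fibre $e_k$. A
nearby regular fibre is a simple curve on the boundary of a tubular
neighbourhood of $e_k$, and it runs twice along $e_k$. So its linking number
with $e_k$ in $M_k\cong\R^3$ is odd. Up to orientation, all regular fibres in
this component of $\mathcal S$ are homotopic in the complement of $e_k$. Hence
they all have odd linking number with $e_k$.

Let $z_k$ be the point obtained from $x_k$ in the previous proof. By
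\eqref{eq:z} and \eqref{eq:ell}, $\rho(z_k)\le C\rho(x_k)^{2/3}$, while
$d(x_k,z_k)\ge\rho(x_k)-\rho(z_k)$ and $\rho(x_k)\to\infty$. By Lemma
\ref{lem:contract}, for large $k$ the regular fibres near $z_k$ are
contractible in a ball which misses $e_k$. Their linking number with $e_k$ is
therefore zero, a contradiction.
\end{proof}

\section{Following a short loop backwards in time}\label{sec:back-in-time}

In the next two subsections $(M,g(t))_{t\le0}$ is a complete ancient Ricci flow
for which $g(0)$ is a slice. We write $A_t$ for the filling area with respect
to $g(t)$. If $x$ is $\eps_0$-thin at time $t$, we denote the fibre through $x$
by $f_{x,t}$ and put $A(x,t)=A_t(f_{x,t})$.

\subsection{Growth of the filling area}

The following estimate is due to Hamilton \cite{H99}; see also Perelman
\cite{P3}.

\begin{lem}\label{lem:disc}
Let $\gamma$ be a smooth embedded closed curve, and let $\kappa(t)$ be its
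total curvature with respect to $g(t)$. Then, for $t_1<t_2$,
\[
A_{t_1}(\gamma)\ge A_{t_2}(\gamma)+\int_{t_1}^{t_2}\bigl(4\pi-2\kappa(t)\bigr)\,dt .
\]
\end{lem}

\begin{proof}
Fix $t$. We first check that a disc of least area exists. Choose a sublevel set
$C_\alpha$ with $\gamma$ in its interior. On an open $3$-cell containing
$C_\alpha$, choose a complete metric $g'$ with a cylindrical end such that
$g'=g(t)$ on $C_\alpha$ and $g'>g(t)$ elsewhere. Morrey's theorem \cite{Mo}
gives a minimizing disc $D$ for $g'$. Since $C_\alpha$ is a $1$-Lipschitz
retract of $M$, this disc lies in $C_\alpha$ and also minimizes for $g(t)$. It
is a branched minimal immersion, smooth up to the boundary.

Let $K_D$ be the Gauss curvature of $D$. As $K\ge0$, the Gauss equation gives
$\tr_{TD}\Ric\ge2K(TD)\ge2K_D$. By Gauss-Bonnet,
$\int_DK_D\ge2\pi-\kappa(t)$, since branch points only increase the left hand
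side. Keeping $D$ fixed, we get
$\frac{d}{dt}\area(D)=-\int_D\tr_{TD}\Ric\le-4\pi+2\kappa(t)$. This bounds the
upper right derivative of the nonincreasing function $t\mapsto A_t(\gamma)$,
and the lemma follows by integration.
\end{proof}

\begin{lem}\label{lem:step}
There is a universal $\rho_1\ge2/\eps_0$ such that, if $1\le\ell(x,t)\le2$ and
$\rho(x,t)\ge\rho_1$, then $x$ is $\eps_0$-thin at time $t-1$ and
\[
A(x,t-1)\ge A(x,t)+1 .
\]
\end{lem}

\begin{proof}
Consider a sequence of counterexamples with $t=0$ and $\rho(x,0)\to\infty$. By
Lemma \ref{lem:reg}(c), Shi's estimates, Lemma \ref{lem:models} and Corollary
\ref{cor:untwisted}, the flows subconverge smoothly on $[-1,0]$ to a static
solution homothetic to $N_1$. By Lemma \ref{lem:seifert}(b), both $f_{x,0}$ and
$f_{x,-1}$ converge in $C^2$ to the closed geodesic fibre through the base
point. So eventually $f_{x,0}$ has total curvature at most $1$ at all times in
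$[-1,0]$, and the two curves bound an annulus of $g(-1)$-area at most $1$.
Lemma \ref{lem:disc} gives $A(x,-1)\ge A(x,0)+4\pi-3$, a contradiction.
\end{proof}

\subsection{Thin points stay thin}

\begin{prop}\label{prop:persist}
There is a universal $\eps_1>0$ with the following property. If $x$ is
$\eps_1$-thin at time $0$ and $\ell(x,0)=1$, then $\ell(x,t)$ is nonincreasing
in $t$, and
\[
1\le\ell(x,t)\le2,\qquad \rho(x,t)\ge c\,|t|^{3/5}\qquad\text{for all }t\le0 .
\]
\end{prop}

\begin{proof}
We omit $x$ from the notation and assume $\eps_1<1/\rho_1$. Let
$\tau_*\in(0,\infty]$ be maximal such that $\ell\le2$ and $\rho\ge\rho_1$ on
$(-\tau_*,0]$. At these times the shortest geodesic loops at $x$ have no
conjugate points. So there are finitely many of them, they vary smoothly with
$t$, and the length of such a loop $\gamma$ has derivative
$-\int_\gamma\Ric(\dot\gamma,\dot\gamma)\,ds$. Thus $\ell$ is locally
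Lipschitz, and almost everywhere
\begin{equation}\label{eq:dl}
-\rho^{-2}\le\tfrac{d}{dt}\log\ell\le0 .
\end{equation}
In particular $\ell\ge1$. Iterating Lemma \ref{lem:step} gives
$A(-\tau)\ge\tau-1$ for $0\le\tau<\tau_*$. Proposition \ref{prop:fill},
together with $\rho\ge\rho_1$ for $\tau\le2$, then yields
$\rho(-\tau)\ge c\tau^{3/5}$. On the other hand, Lemma \ref{lem:reg}(c) gives
$\rho(-\tau)\ge c_0/\eps_1$ for $\tau\le c_0\eps_1^{-2}$. Combining the two,
\[
\rho(-\tau)\ge c\max\{\eps_1^{-1},\tau^{3/5}\}\qquad\text{for }0\le\tau<\tau_*,
\]
with $c$ independent of $\eps_1$. By \eqref{eq:dl},
\[
\log\ell(-\tau)\le C\int_0^\infty\min\{\eps_1^2,s^{-6/5}\}\,ds
=6C\eps_1^{1/3}.
\]
If $\eps_1$ is small, we conclude that $\ell\le3/2$ and $\rho\ge2\rho_1$ on
$(-\tau_*,0]$. By continuity, $\tau_*=\infty$.
\end{proof}

\begin{cor}\label{cor:same}
Let $x$ be $\eps_1$-thin at time $0$. Then
$\ell_\infty(x)=\lim_{t\to-\infty}\ell(x,t)$ exists and lies in
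$[\ell(x,0),2\ell(x,0)]$, and $(M,g(t),x)$ converges smoothly to
$\R^2\times\R/\ell_\infty(x)\Z$ as $t\to-\infty$. If $y$ is also
$\eps_1$-thin at time $0$, then $\ell_\infty(y)=\ell_\infty(x)$. In particular,
\begin{equation}\label{eq:compare}
\ell(x,0)\le2\,\ell(y,0).
\end{equation}
\end{cor}

\begin{proof}
The assertions about $x$ follow from Proposition \ref{prop:persist} after
scaling, together with Lemma \ref{lem:models} and Corollary
\ref{cor:untwisted}. Both $\rho(x,t)$ and $\rho(y,t)$ are bounded below by a
positive multiple of $|t|^{3/5}$. By Theorem \ref{thm:perelman}(c), the
distance $d_t(x,y)$ changes at a rate $O(|t|^{-3/5})$, so
$d_t(x,y)=O(|t|^{2/5})$. For very negative $t$, the minimal geodesics from $x$
to $y$ therefore lie in $B_t(x,\rho(x,t))$. This improves the estimate to
$|\frac{d}{dt}\log d_t(x,y)|\le\rho(x,t)^{-2}$, which is integrable. Hence
$d_t(x,y)$ stays bounded, and $y$ subconverges to a point of
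$\R^2\times\R/\ell_\infty(x)\Z$. The injectivity radius of this manifold is
constant, so $\ell_\infty(y)=\ell_\infty(x)$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:bounded} and \ref{thm:dichotomy}}

\begin{prop}\label{prop:slice}
Every slice $(M,g)$ has bounded curvature.
\end{prop}

\begin{proof}
Suppose there are points $p_k$ with $\rho(p_k)\to0$. They tend to infinity in
$M$. We will find $\eps_1$-thin points at which $\ell$ is arbitrarily small,
contradicting \eqref{eq:compare}.

If infinitely many $p_k$ are $\eps_1$-thin, we are done. Otherwise
$(M,\rho(p_k)^{-2}g,p_k)$ subconverges smoothly to a complete manifold $N$, by
Lemma \ref{lem:reg}(b). It is not flat, because its scalar curvature equals $1$
somewhere in the closed unit ball. By splitting at infinity,
$N=\Sigma\times\R$. The level sets through $p_k$ of a fixed Busemann function
on $M$ have diameters bounded away from zero. After rescaling these diameters
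tend to infinity, so Lemma \ref{lem:cone}(i) shows that the cone at infinity of
$N$ is not a line. Hence $\Sigma$ is noncompact.

The curvature estimates of Lemma \ref{lem:reg}(a) pass to balls in $N$. As $N$
is not flat, it cannot have Euclidean volume growth. Choose
$q_j\in\Sigma\times\{0\}$ tending to infinity, and choose $s_j$ such that
$B(q_j,s_j)$ has half the volume of a Euclidean ball of the same radius. The
lack of Euclidean volume growth implies that $s_j$ exists and that
$s_j/d(q_1,q_j)\to0$. By the same curvature estimates, $(N,s_j^{-2}g_N,q_j)$
subconverges smoothly. Splitting at infinity, applied to $\Sigma$, shows that
the limit splits off $\R^2$. So the limit is flat, and its injectivity radius
at the base point is less than $1$ by the choice of $s_j$.

Thus $\ell(q_j)/\rho(q_j)\to0$ in $N$. Fix $j$ such that this ratio is less
than $\eps_1$. For large $k$, the points of $M$ which correspond to $q_j$ are
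$\eps_1$-thin, and at these points $\ell=O(\rho(p_k))$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:bounded}]
We may assume that $M$ is simply connected. By Theorem \ref{thm:chen}(a),
$K\ge0$. We claim that the curvature is bounded on compact time intervals. This
is clear if $M$ is compact. Otherwise the soul of $(M,g(t))$ is a point or a
$2$-sphere. In the first case $g(t)$ is flat or a slice. In the second case $M$
has two ends, so $g(t)$ is the product of a line with a metric on $\Sph^2$.
In view of Proposition \ref{prop:slice}, each $g(t)$ has bounded curvature.

A bound at time $t$ gives a bound on some interval $[t-\delta,t]$ by Lemma
\ref{lem:reg}(c), whose proof does not use the topology of $M$. If $t<0$, it
also gives a bound on some interval $[t,t+\delta]$, because by Theorem
\ref{thm:chen}(b) the flow agrees there with Shi's solution \cite{Shi}. This
proves the claim. Theorem \ref{thm:harnack} now gives
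$\frac{\partial}{\partial t}\scal\ge0$, so the bound for the scalar curvature
at time $0$ holds at all earlier times.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:dichotomy}]
If some $g(t)$ has an $\eps_1$-thin point, Corollary \ref{cor:same} gives the
convergence in (b). Any two points as in (b) are $\eps_1$-thin at all
sufficiently early times, so they give the same $\ell_\infty$. If there is no
$\eps_1$-thin point, the flow is $\kappa$-noncollapsed on all scales for some
$\kappa>0$. By Theorem \ref{thm:bounded} it is a $\kappa$-solution, and Brendle
\cite{Br} proved that the only $\kappa$-solution on $\R^3$ is the Bryant
soliton. Finally, a $\kappa$-noncollapsed flow cannot have a flat
$\R^2\times\Sph^1$ as a limit, so (a) excludes (b).
\end{proof}

\section{An eternal positively curved solution with unbounded curvature}
\label{sec:example}

\subsection{Initial metrics from measures}

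Let $\mu$ be a finite measure of full support on $\Sph^2\subset\R^3$. For
$(x,t)\in\R^3\times\R$ put
\[
W(x,t)=e^t\int_{\Sph^2}e^{\langle\omega,x\rangle/2}\,d\mu(\omega),
\qquad F=-2\log W .
\]
We write $D$ for Euclidean derivatives in $x$. Then $-DF$ is the mean, and
$-2D^2F$ is the covariance, of $\omega$ with respect to the probability measure
proportional to $e^{\langle\omega,x\rangle/2}\mu$. Since $|\omega|=1$, this
gives
\begin{equation}\label{eq:F}
\partial_tF=-2,\qquad |DF|\le1,\qquad D^2F\le0,\qquad
\tr D^2F=-\tfrac12\bigl(1-|DF|^2\bigr).
\end{equation}
If $\omega$ is an atom of $\mu$, then
\[
F\le F_\omega:=-2t-\langle\omega,x\rangle-2\log\mu(\{\omega\}).
\]

Let $t_0$ be such that $\Omega=\{F(\cdot,t_0)>0\}$ is nonempty. The function
$W(\cdot,t_0)$ is proper and has positive definite Hessian. So
\[
M=\{(x,z)\in\R^3\times\C:\ |z|^2+W(x,t_0)=1\}
\]
is a smooth $4$-sphere with positive definite second fundamental form, hence
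with positive curvature operator. Let $g(t)$, $t\in[t_0,T)$, be the maximal
Ricci flow which starts at the induced metric. By Hamilton \cite{H86}, the
curvature operator stays positive and $\min\scal\to\infty$ as $t\to T$.

The flow is invariant under the action of $\mathrm O(2)$ on $z$, whose fixed
point set is $Z=\{z=0\}$. On $M\setminus Z=\Omega\times\Sph^1$ we use the
coordinates $x$ and $\theta=\arg z$, in which
\[
g(t)=h(t)+\phi(x,t)^2d\theta^2 .
\]
We identify $x\in\Omega$ with the point $(x,\theta=0)$. The function $\phi$ is
nonincreasing in $t$, so $\phi\le1$. It is concave with respect to $h(t)$,
because $\nabla^2\phi(e,e)=-\phi K(e,\partial_\theta)$ for unit vectors $e$. Let
$\hat g=dx^2+d\theta^2$. At time $t_0$ we have $\phi^2=1-W$ and
$h=dx^2+d\phi^2$. Since $|D^jW|\le W$ for all $j$, it follows that
\begin{equation}\label{eq:initial}
|D^j(g(t_0)-\hat g)|\le C_jW\qquad\text{wherever }W(\cdot,t_0)\le\tfrac12 .
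\end{equation}

\subsection{An identity for the filling area}

For $x\in\Omega$ put
\[
a(x,t)=\inf_\gamma\int_\gamma\phi\,ds_{h(t)},
\]
where $\gamma$ runs over the curves from $x$ to $\partial\Omega$. Thus $2\pi a$
is the least area of a disc of revolution bounded by the orbit of $x$. The
function $a$ is continuous, positive and nonincreasing in $t$, and
$a(x,t)\le d_t(x,Z)$.

\begin{lem}\label{lem:support}
For each $(x,t)$ there are a smooth function $\bar a\ge a$ defined near
$(x,t)$, with $\bar a(x,t)=a(x,t)$, and an $h(t)$-orthonormal basis
$\nu,e_1,e_2$ at $x$, such that at $(x,t)$ we have $\nabla\bar a=\phi\nu$,
$\nabla^2\bar a(e_i,e_i)\le0$ and
\begin{equation}\label{eq:identity}
\partial_t\bar a=-2+2\,\partial_\nu\phi+\sum_{i=1}^2\nabla^2\bar a(e_i,e_i).
\end{equation}
In particular, for $t_1<t_2$,
\begin{equation}\label{eq:decay}
a(x,t_2)\le a(x,t_1)-2\int_{t_1}^{t_2}\bigl(1-|\nabla\phi|(x,t)\bigr)\,dt .
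\end{equation}
\end{lem}

\begin{proof}
The function $a$ is the distance to $\partial\Omega$ in the metric $\phi^2h$.
By the Hopf-Rinow argument it is realized by a geodesic $\gamma$ of this metric,
along which $\phi\to0$. Rotating $\gamma$ gives a minimal surface of area
$2\pi a(x,t)$. Parametrize $\gamma$ so that $|\dot\gamma|_h=\phi$. Since $\phi$
is Lipschitz, the parameter runs over a half-line. We thus obtain an
equivariant conformal harmonic map $u$ of finite energy on the punctured unit
disc. It extends smoothly over the origin by \cite[Theorem 3.6]{SU}. In normal
coordinates at $u(0)\in Z$, its leading term is $\mathrm{Re}(\xi\zeta^m)$ with
$\xi\ne0$ and $m\ge1$. The circle acts on $T_{u(0)}M$ with weights $0$ and
$\pm1$, so equivariance forces $m=1$. Hence $u$ is an immersed minimal disc
$\mathcal D$.

Let $\nu$ be the outward radial unit field on $\mathcal D$. Choose an
orthonormal normal frame $e_1,e_2$ which is parallel along $\gamma$ for the
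normal connection, and extend it by rotation. The derivative
$\nabla_{\partial_\theta}e_i$ is a multiple of $\partial_\theta$, which is
tangent to $\mathcal D$. So the frame is parallel on the punctured disc, and it
extends smoothly over the origin.

Let $\psi$ be a radial cutoff function which vanishes near the origin and
equals $1$ near $\partial\mathcal D$. For $y=\exp_x(s_0\nu+s_1e_1+s_2e_2)$ near
$x$, let $2\pi\bar a(y,t')$ be the $g(t')$-area of the disc
$\exp_u(s_0\psi\nu+s_1e_1+s_2e_2)$, where $\exp$ refers to $g(t)$. This is a
disc of revolution bounded by the orbit of $y$, so $\bar a\ge a$. The first
variation formula gives $\nabla\bar a=\phi\nu$. If $\tau_1,\tau_2$ is an
orthonormal basis tangent to $\mathcal D$, the second variation formula gives
\[
2\pi\,\nabla^2\bar a(e_i,e_i)
=-\int_{\mathcal D}\Bigl(|\langle\II,e_i\rangle|^2+\sum_jK(\tau_j,e_i)\Bigr)\le0 .
\]
The Gauss equation reads $2K(\tau_1,\tau_2)=2K_{\mathcal D}+|\II|^2$. Therefore
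\[
2\pi\,\partial_t\bar a=-\int_{\mathcal D}\sum_j\Ric(\tau_j,\tau_j)
=-\int_{\mathcal D}\Bigl(2K_{\mathcal D}+|\II|^2+\sum_{i,j}K(\tau_j,e_i)\Bigr).
\]
By Gauss-Bonnet, $\int_{\mathcal D}K_{\mathcal D}=2\pi(1-\partial_\nu\phi)$,
which proves \eqref{eq:identity}. In particular the upper right derivative of
$a(x,\cdot)$ is at most $-2+2|\nabla\phi|$, and \eqref{eq:decay} follows.
\end{proof}

\subsection{Estimates which do not depend on the initial time}

\begin{prop}\label{prop:bulk}
There is a universal $L>0$ with the following property. If $t\ge t_0$ and
$\max F(\cdot,t)>L$, then $t<T$, and on $U_t=\{F(\cdot,t)\ge L\}$ we have
\[
\tfrac12\hat g\le g(t)\le2\hat g,\qquad a\ge F-3,\qquad\text{and}\qquad
a\le F_\omega+3\ \text{ for each atom $\omega$ of $\mu$}.
\]
\end{prop}

\begin{proof}
Put $w=e^{L/2}W=e^{-(F-L)/2}$. Then $\partial_tw=w$, $\tr D^2w=w/4$ and
$|Dw|,|D^2w|\le w$. So there is a universal $\eta>0$ such that
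$\Delta_gw\le w/2$ wherever $|g-\hat g|+|Dg|\le\eta$.

We use a large radius $r$ and put $\delta=C_*r^{-2}$, where $C_*$ is a
universal constant determined in Step 3. We first choose $r$ large, and then
$L\ge100r$ large depending on $r$. The constants $C$ below do not depend on
$C_*$, $r$ or $L$. Let $V_t$ be the closed Euclidean $r$-neighbourhood of
$U_t$. The sets $U_t$ and $V_t$ are compact and shrink as $t$ increases, and
$w\le e^{r/2}$ on $V_t$.

Let $t_1<T$ satisfy $\max F(\cdot,t_1)>L$, and suppose that for all
$t\in[t_0,t_1]$
\begin{equation}\label{eq:boot}
\scal\le\delta\ \text{ on }V_t,\qquad\quad |g-\hat g|+|Dg|\le\eta\ \text{ on }U_t .
\end{equation}
By \eqref{eq:initial}, both inequalities hold strictly at time $t_0$ if $L$ is
large. In Steps 1 to 3 we show that \eqref{eq:boot} implies the same
inequalities with $\delta/2$ and $\eta/2$.

\smallskip
\emph{Step 1: the metric is almost flat.} On the sets $U_t$ we have
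$(\partial_t-\Delta)\scal=2|\Ric|^2\le\delta\scal$ and
$(\partial_t-\Delta)w\ge w/2\ge\delta w$. Moreover $\scal\le\delta w$ on
$\partial U_t$, where $w=1$, and on $U_{t_0}$ by \eqref{eq:initial}. The
maximum principle gives $\scal\le\delta w$ on $U_t$, and so
\[
\scal\le\delta\min\{1,w\}\qquad\text{on }V_t .
\]
We integrate this in time at a fixed point, where $w$ is a multiple of $e^t$.
Together with \eqref{eq:initial} we obtain $|g-\hat g|\le C\delta w$ on $U_t$
and $|g-\hat g|\le C\delta r$ on $V_t$. Since $\delta r=C_*/r$ is small,
\begin{equation}\label{eq:C0}
\tfrac12\hat g\le g(t)\le2\hat g\qquad\text{on }V_t .
\end{equation}
Shi's local estimates, in the form which is valid up to the initial time
\cite[Theorem 3.29]{MT}, give $|\nabla^2\Rm|\le C$ on unit balls centred in
$U_t$. On such a ball $w$ varies by a bounded factor. By interpolation,
$|\nabla\Rm|\le C\sqrt{\delta w}$ on $U_t$. Integrating the evolution equation
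of the Christoffel symbols, we find
\begin{equation}\label{eq:C1}
|g-\hat g|+|Dg|\le CE\quad\text{on }U_t,\qquad\text{where }E=\sqrt{\delta w}.
\end{equation}
For large $r$ the right hand side is at most $\eta/2$.

\smallskip
\emph{Step 2: the set $Z$ stays far away.} We claim that on $U_t$
\begin{equation}\label{eq:barrier}
a>\chi(F),\qquad\text{where }\chi(F)=F-2-e^{-(F-L)/4}.
\end{equation}
At time $t_0$ the function $F$ is $1$-Lipschitz and $\phi\ge1-e^{-F/2}$. Hence
$a\ge\int_0^F(1-e^{-s/2})\,ds\ge F-2$, and \eqref{eq:barrier} holds.

Suppose that equality occurs for the first time at $(x,t)$, with $x\in U_t$ and
$t\le t_1$. Let $\bar a$ be as in Lemma \ref{lem:support}. Then
$\bar a-\chi(F)$ has a local minimum at $(x,t)$ on the set
$\{(y,t'):F\ge L,\ t'\le t\}$. If $F(x,t)=L$, then $DF\ne0$ at $(x,t)$, because
$F$ is concave and $\max F(\cdot,t)>L$. So whether or not $x$ lies on
$\partial U_t$, we have at $(x,t)$
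\begin{equation}\label{eq:lagrange}
\phi\nu=\nabla\bar a=\lambda\nabla F\qquad\text{for some }
\lambda\ge\chi'(F)=1+\tfrac14\sqrt w .
\end{equation}
In particular $\nabla F\neq0$, and $e_1,e_2$ are tangent to the level set of
$F$. Restricting $\bar a$ to the space-time level set of $F$ through $(x,t)$,
we obtain
\[
\partial_t\bar a\le\lambda\,\partial_tF=-2\lambda,\qquad\quad
\nabla^2\bar a(e_i,e_i)\ge\lambda\nabla^2F(e_i,e_i).
\]
Put $p=|DF|\le1$. By \eqref{eq:C1} and \eqref{eq:lagrange},
$|\lambda p-1|\le CE$ and $|\nabla\phi|\le CE$. By \eqref{eq:F} and
\eqref{eq:C1},
\[
\sum_i\nabla^2F(e_i,e_i)\ge(1+CE)\tr D^2F-CEp\ge-\tfrac32(1-p)-CEp .
\]
Inserting all this in \eqref{eq:identity} gives
\[
-2\lambda\ge-2-\tfrac32(\lambda-\lambda p)-CE\ge-2-\tfrac32(\lambda-1)-CE .
\]
Thus $\lambda-1\le C\sqrt{\delta w}$. For large $r$ this contradicts
\eqref{eq:lagrange}, which proves \eqref{eq:barrier}. In particular,
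$d_t(\cdot,Z)\ge a\ge F-3>40r$ on $U_t$.

\smallskip
\emph{Step 3: the curvature bound improves.} Let $x\in U_t$, and lift the flow
to the universal cover $\Omega\times\R$ of $M\setminus Z$. At time $t$ and at
all earlier times, the ball of radius $40r$ about $x$ is relatively compact by
Step 2, and has volume at least $cr^4$ by \eqref{eq:C0}. Theorem
\ref{thm:perelman}(a) gives
\[
\scal_{g(t')}\le\frac{C}{\min\{r^2,t'-t_0\}}\qquad
\text{on }B_{t'}(x,10r),\ \text{ for }t_0<t'\le t .
\]
By \eqref{eq:initial}, $|\Rm|\le(10r)^{-2}$ on $B_{t_0}(x,10r)$ at time $t_0$
if $L$ is large. Using Theorem \ref{thm:chen}(c) when $t\le t_0+r^2$, we
conclude in all cases that $\scal_{g(t)}\le C'r^{-2}$ on $B_t(x,5r)$, with a
universal $C'$. By \eqref{eq:C0} these balls cover $V_t$. We take $C_*=2C'$,
and then $\scal\le\delta/2$ on $V_t$.

\smallskip
By continuity, \eqref{eq:boot} holds as long as the flow exists and
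$\max F(\cdot,t)>L$. Since $\min\scal\to\infty$ as $t\to T$, the flow does
exist at all times with $\max F(\cdot,t)>L$. So \eqref{eq:C0}, \eqref{eq:C1}
and \eqref{eq:barrier} hold at all these times.

\smallskip
\emph{Step 4: the upper bound for $a$.} The straight line from $x$ in the
direction of an atom $\omega$ reaches $\partial\Omega$ within Euclidean
distance $F_\omega(x,t_0)$. Along this line, $\phi(\cdot,t_0)=\sqrt{1-W}$ is
concave with values in $[0,1]$, so its total variation is at most $2$. Hence
$a(x,t_0)\le F_\omega(x,t_0)+2$. For $x\in U_t$, \eqref{eq:C1} gives
$2\int_{t_0}^t|\nabla\phi|(x,t')\,dt'\le C\sqrt\delta\le1$. Now
\eqref{eq:decay} yields $a(x,t)\le F_\omega(x,t)+3$.
\end{proof}

The next lemma detects curvature near a sharp edge. We write
$x=(x_1,y)\in\R\times\R^2$.

\begin{lem}\label{lem:edge}
Let $\mu$ be invariant under $x_1\mapsto-x_1$, and let $t\ge t_0$. Suppose that
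$U_t$ contains a Euclidean disc of radius $R$ in the plane $\{x_1=0\}$, that
its centre $x$ satisfies $a(x,t)\le S$, and that $\max F(\cdot,t+S)>L$. Then
there is $q\in M$ with $d_{t+S}(x,q)\le2$ and
\[
\int_t^{t+S}\scal_{g(t')}(q)\,dt'\ge\log(R/4).
\]
\end{lem}

\begin{proof}
The surface $P=\{x_1=0,\ \mathrm{Im}\,z=0\}\subset M$ is the common fixed point
set of two isometric reflections. So it is totally geodesic at all times, and
$\nabla\phi$ is tangent to it.

Suppose that at time $t+S$ the distance in $P$ from $x$ to $Z$ exceeds $2$.
Then this is also true at all earlier times. Since $\phi$ is concave and
positive along the geodesic of length $2$ from $x$ in the direction
$-\nabla\phi$, we get $|\nabla\phi|(x,t')\le1/2$ for $t'\le t+S$. By
\eqref{eq:decay}, $a(x,t+S)\le a(x,t)-S\le0$, which is impossible.

Hence there is a curve in $P$ from $x$ to $Z$ of $g(t+S)$-length at most $2$.
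It has to leave the disc, so its $g(t)$-length is at least $R/2$ by Proposition
\ref{prop:bulk}. At some point $q$ its tangent vector $v$ has therefore shrunk
by a factor of at least $R/4$. As $\frac{d}{dt}\log|v|\ge-\scal$, the lemma
follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:example}}

\emph{The measure.} We place sharper and sharper edges along tangent lines of a
parabola. For $k\ge2$ and $y\in\R^2$ put
\[
y_k=(2^k,4^k),\qquad v_k=\frac{(2^{k+1},-1)}{\sqrt{4^{k+1}+1}},\qquad
l_k(y)=\frac1k\langle v_k,y-y_k\rangle .
\]
Let $\mu$ consist of atoms of mass $\frac12e^{l_k(0)/2}$ at the points
$\omega_k^\pm=(\pm\sqrt{1-k^{-2}},\,v_k/k)$. It is finite because
$l_k(0)\le-2^k/(3k)$. We define $W$, $F$ and $F_\omega$ for this measure by the
same formulas as before. On the plane $\{x_1=0\}$,
\begin{equation}\label{eq:plane}
W=e^t\sum_ke^{l_k(y)/2},\qquad\quad F_{\omega_k^+}=-2t-l_k(y)+2\log2 .
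\end{equation}
For $y=(0,s)$ with $s\to\infty$, each $l_k(y)$ decreases to $-\infty$. Hence
\begin{equation}\label{eq:sup}
\sup F(\cdot,t)=\infty\qquad\text{for every }t\in\R .
\end{equation}
If $j\ne k$ and $m=\max\{j,k\}$, then
\[
\langle v_j,y_k-y_j\rangle=-\frac{(2^k-2^j)^2}{\sqrt{4^{j+1}+1}}\le-\frac{2^m}{12}.
\]
For large $k$ and $|y-y_k|\le k^2$, this gives $l_j(y)\le-2^m/(24m)$. Therefore
\begin{equation}\label{eq:others}
\sup_{|y-y_k|\le k^2}\ \sum_{j\ne k}e^{l_j(y)/2}\longrightarrow0
\qquad\text{as }k\to\infty .
\end{equation}

\smallskip
\emph{The limit flow.} Let $\mu_i$ be the sum of $\mu$ and $1/i$ times the area
measure of $\Sph^2$. The associated functions $F_i$ converge to $F$ locally
uniformly. For large $i$, let $(M_i,g_i(t))$ be the flow constructed from
$\mu_i$ with $t_0=-i$, and let $o\in M_i$ be the point with $x=0$ and
$\theta=0$. For fixed $x\in\R^3$ and large $i$, the segment from $0$ to $x$
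lies in $\{F_i(\cdot,-i)\ge L\}$. So $d_t(o,x)\le2|x|$ at all times.

Fix $t_1>0$. By \eqref{eq:sup} and Proposition \ref{prop:bulk}, for large $i$
the flow exists at time $t_1$, and $g_i(t_1)$ is within a factor $2$ of
$\hat g$ on a fixed Euclidean unit ball. Thus some ball of fixed radius about
$o$ has volume bounded below at time $t_1$. For each $R$, Theorem
\ref{thm:perelman}(b) bounds the curvature of $g_i(t_1)$ on $B_{t_1}(o,R)$,
uniformly for large $i$. Theorem \ref{thm:harnack} extends this to a bound on
$B_{t_1}(o,R)\times[-t_1,t_1]$. In particular $B_{t_1}(o,R)\subset B_0(o,R')$
for some $R'$ independent of $i$, and by \cite{CGT} the injectivity radius of
$g_i(0)$ at $o$ is bounded below.

By Hamilton's compactness argument \cite{H95}, a subsequence converges smoothly
to a Ricci flow $(M_\infty,g(t),o)_{t\in\R}$ with $g(0)$ complete. The metrics
$g(t)$ with $t<0$ are complete because they dominate $g(0)$, and those with
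$t>0$ are complete by the above inclusion of balls. The limit has nonnegative
curvature operator, and Theorem \ref{thm:harnack}, applied to the $g_i$, gives
$\frac{\partial}{\partial t}\scal\ge0$.

\smallskip
\emph{The curvature is unbounded.} Let $t_1\in\R$, and put $S=L+6$ and
$t=t_1-S$. Consider the points
\[
x^k=\bigl(0,\ y_k-k(2t+L+1)v_k\bigr),
\]
at which $-2t-l_k=L+1$. On the closed disc of radius $k/2$ about $x^k$ in
$\{x_1=0\}$ we have $-2t-l_k\ge L+\frac12$. If $k$ is large, then
\eqref{eq:plane} and \eqref{eq:others} show that $F>L$ on this disc. Fix such a
$k$. For large $i$ we have $F_i>L$ on the disc, and Proposition \ref{prop:bulk}
gives
\[
a(x^k,t)\le L+1+2\log2+3\le S .
\]
Lemma \ref{lem:edge} provides points of $M_i$, at $g_i(t_1)$-distance at most
$2|x^k|+2$ from $o$, at which $\int_t^{t_1}\scal\ge\log(k/8)$. They subconverge
to a point $q_k\in M_\infty$ with the same property. Since the scalar curvature
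is nondecreasing in time,
\[
\scal_{g(t_1)}(q_k)\ge\frac{\log(k/8)}{L+6}\longrightarrow\infty
\qquad\text{as }k\to\infty .
\]

\smallskip
\emph{The curvature operator is positive.} Otherwise Hamilton's strong maximum
principle \cite[Section 8]{H86} shows that, for all sufficiently negative
times, the holonomy algebra is a fixed proper subalgebra of $\mathfrak{so}(4)$.
The reflections $x_1\mapsto-x_1$ fix $o$ and converge to an isometry of the
limit, so this subalgebra is normalized by a reflection. The irreducible proper
subalgebras, $\mathfrak{su}(2)$ and $\mathfrak u(2)$, do not have this
property, since a reflection interchanges self-dual and anti-self-dual forms.
Hence the universal cover is, for these times, a product of complete ancient
flows of dimension at most $3$. By Theorem \ref{thm:bounded} it has bounded
curvature, a contradiction.

So $\Rm>0$. Since $M_\infty$ is noncompact, it is diffeomorphic to $\R^4$ by
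the soul theorem \cite{CG}. \qed

\appendix

\section{Results about the Ricci flow}

\begin{thm}[B.-L.~Chen, {\cite[Corollary 2.4, Theorems 1.1 and 3.1]{Chen}}]
\label{thm:chen}\leavevmode
\begin{enumerate}
\item[(a)] A complete three-dimensional ancient Ricci flow has $K\ge0$.
\item[(b)] Two complete Ricci flows which start at the same noncompact
$3$-manifold with $0\le\Rm\le K_0$ agree for $0\le t<1/(4K_0)$, as long as both
are defined.
\item[(c)] Let $(M^n,g(t))_{t\in[0,T]}$ be a Ricci flow, and let $\Lambda\ge1$.
Suppose that the balls $B_t(x,r)$ are relatively compact, that $|\Rm|\le r^{-2}$
on $B_0(x,r)$ at time $0$, and that $|\Rm|\le\Lambda/t$ on $B_t(x,r)$ for
$t>0$. Then $|\Rm|\le4e^{C(n)\Lambda}r^{-2}$ on $B_t(x,r/2)$ for all
$t\in[0,T]$.
\end{enumerate}
\end{thm}

\begin{thm}[Perelman, {\cite[11.6 and 8.3]{P1}}; see also
{\cite[Corollary 45.1]{KL}}]\label{thm:perelman}
For all $n$ and $v>0$ there are $C,\tau>0$ such that the following holds. Let
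$(M^n,g(t))_{t\in[t_0,0]}$ be a possibly incomplete Ricci flow with nonnegative
curvature operator, and let $B_0(x,r)$ be relatively compact.
\begin{enumerate}
\item[(a)] If $t_0\ge-r^2$ and $\vol_{g(t)}B_t(x,r)\ge vr^n$ for all $t$, then
$\scal\le C/(t-t_0)$ on $B_t(x,r/4)$.
\item[(b)] If $t_0\le-2\tau r^2$ and $\vol_{g(0)}B_0(x,r)\ge vr^n$, then
$\scal\le Cr^{-2}$ on $B_t(x,r/4)$ for $-\tau r^2/2\le t\le0$.
\end{enumerate}
Moreover, for any complete Ricci flow:
\begin{enumerate}
\item[(c)] If $\Ric\le r^{-2}$ on $B_t(x,r)\cup B_t(y,r)$ at time $t$, then
$\frac{d}{dt}d_t(x,y)\ge-C(n)/r$ in the sense of forward difference quotients.
\end{enumerate}
\end{thm}

\begin{thm}[Hamilton, \cite{H93}]\label{thm:harnack}
On a complete Ricci flow $(M,g(t))_{t\in[t_0,t_1]}$ with bounded nonnegative
curvature operator, $(t-t_0)\scal$ is pointwise nondecreasing in $t$.
\end{thm}

\section{Results from three-dimensional topology}

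\begin{thm}[Papakyriakopoulos, {\cite[\S31]{Pa}}]\label{thm:papa}
The fundamental group of a connected open subset of $\Sph^3$ is torsion free.
\end{thm}

\begin{thm}[cf.\ {\cite[Lemma 3.2]{Sc}}]\label{thm:seifert}
In a connected Seifert fibred $3$-manifold which is not covered by $\Sph^3$, a
regular fibre has infinite order in the fundamental group.
\end{thm}

\end{document}
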